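# Edge Dominating Set in Subexponential Time and Polynomial Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds an edge dominating set of size at most $k$, or reports that none exists, in time $2^{O(k(\log\log k)^{3/2}/\sqrt{\log k})}|G|^{O(1)}$ and polynomial space. The best previous polynomial-space bound was $O^*(2.2351^k)$. The best previous time bound had $(\log\log k)^4$ in place of $(\log\log k)^{3/2}$ and relied on the recent subexponential SAT algorithms. Our proof does not use them.

## 1. Introduction

An *edge dominating set* of a graph $G$ is a set of edges whose endpoints form a vertex cover. Edge Dominating Set asks whether there is one with at most $k$ edges. The table omits polynomial factors.

| Source | Time | Space |
|---|---|---|
| Fernau [1] | $2.6181^k$ | polynomial |
| Xiao, Kloks, Poon [2] | $2.3147^k$ | polynomial |
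| Iwaide, Nagamochi [3] | $2.2351^k$ | polynomial |
| Kundu, Panolan, Saurabh, Zehavi [4, Theorem 1.4] | $2^{O(k(\log\log k)^4/\sqrt{\log k})}$ | no bound stated |
| **This paper** | $2^{O(k(\log\log k)^{3/2}/\sqrt{\log k})}$ | polynomial |

The theorem of [4] is stated under a quantitative assumption on SAT. The assumption is drawn from the 2026 manuscripts of OpenAI and of Claude (Anthropic) that refute the Exponential Time Hypothesis (ETH) [5]. The sparsification procedures of [4], as described there, store tables of superpolynomial size.

**Theorem 1.** *There is a deterministic algorithm that, given a graph $G$ and an integer $k\ge 4$, finds an edge dominating set of size at most $k$ or reports that none exists. It runs in time*
$$2^{O\left(k(\log\log k)^{3/2}/\sqrt{\log k}\right)}\,|G|^{O(1)}$$
*and uses $|G|^{O(1)}$ space.*

To my knowledge, this is the first algorithm for the problem with both time $2^{o(k)}|G|^{O(1)}$ and polynomial space. It also lowers the best known exponent by a factor of $(\log\log k)^{5/2}$, and it is unconditional. By the reductions of Yannakakis and Gavril [6], the same bounds hold for Minimum Maximal Matching and Matrix Domination.

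**Method.** Sections 3 and 4 show how to count configurations in which only $O(k)$ out of $k\operatorname{polylog}k$ local conditions are selected. Section 5 shows how to enforce $k\operatorname{polylog}k$ further conditions at the same asymptotic cost. This requires that those conditions depend on only $O(k)$ bits, and it gives the count only modulo $2^{O(k)}$. Sections 6 and 7 encode edge domination so that both restrictions are harmless.

**Credit.** Theorem 1 contradicts ETH, and priority for refuting ETH belongs to [5]. I know those manuscripts only through their quoted statements. Sections 3–5 are proved from scratch, but their methods may overlap with [5], and I claim no priority for them.

Several ingredients are borrowed:

- The entropy estimate in Lemma 2 is the proof of Chang's inequality by Impagliazzo, Moore and Russell [7].
- Testing a disjunction by random parities goes back to Razborov [8].
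- The reformulation through vertex covers is standard [1, 2].
- Lemma 7 is the canonical-solution and frequency argument of [4], run without storing its list.
- Lemma 8 adapts an argument of Fenner, Gurjar and Thierauf [9].

## 2. Conventions

We may assume that $k\le |E(G)|$. We may also assume that $k$ exceeds a large absolute constant, since otherwise exhaustive search takes polynomial time. Put
$$\lambda=\lceil\log_2k\rceil,\qquad \eta=\log_2\lambda,\qquad \tau=k\eta^{3/2}/\sqrt\lambda .$$
A quantity is **small** if it is at most $\lambda^{O(1)}$, and **near-linear** if it is at most $k\lambda^{O(1)}$. A computation is **fast** if it is deterministic and uses time $2^{O(\tau)}|G|^{O(1)}$ and space $|G|^{O(1)}$.

Enumerations produce one item at a time and store no past output. Thus a constant number of nested fast loops is fast.

For $0<r\le n$, an $n$-element set has at most $(en/r)^r$ subsets of size at most $r$. Consequently:

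> **(B)** If $r\ge k/\lambda^2$, a set of near-linear size has at most $2^{O(r\eta)}$ subsets of size at most $r$.

Rows and columns of matrices are ordered. We write $A[S,T]$ for the submatrix with rows $S$ and columns $T$. The empty determinant is $1$. We use the following fact about signs, and its analogue for columns.

> **(S)** Divide the rows into consecutive blocks and permute the blocks. Then $\det A[S,T]$ changes by a sign that depends only on how many elements $S$ has in each block.

## 3. Sums of minors of a monotone matrix

Suppose every row and column of a matrix $A$ has a label in $\{0,1\}^s$. Call $A$ *monotone* if $A[a,b]\neq0$ implies that the label of $a$ is coordinatewise at most the label of $b$. For a set $S$ of rows or columns, let $S_x$ be its part with label $x$.

**Lemma 2.** *Let $s=\Theta(\lambda)$ with $2^s\le\sqrt k$, and let $A$ be a monotone matrix with entries in $\{0,\pm1\}$. Assume:*

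1. *Rows with equal labels are consecutive, and so are columns with equal labels.*
2. *Each label occurs on at most $\mu$ rows and at most $\mu$ columns, where $L=\mu2^s$ is near-linear.*
3. *For each label $x$, the function $f_x$ can be evaluated fast and takes integer values with $k^{O(1)}$ bits.*

*Then, for $p=O(k)$, the following sum can be computed fast:*
$$\Phi(A,f,p)=\sum_{|S|=|T|=p}\det A[S,T]\prod_x f_x(S_x,T_x).$$

**Proof.** The algorithm is recursive. If $p\le k/\lambda$, it sums directly over the $2^{O(k\eta/\lambda)}$ terms. Otherwise, it makes calls that have one label coordinate fewer and parameter at most $3p/4$. The depth is therefore $O(\eta)$, and the number $s'$ of remaining coordinates is always at least $s/2$.

*Step 1: fix a profile.* The profile of $(S,T)$ is the list of all the numbers $|S_x|$ and $|T_x|$. There are at most $(p+1)^{2^{s+1}}=2^{O(\sqrt k\,\lambda)}$ profiles, and we add up their contributions one at a time. To restrict the sum to one profile, set $f_x$ to zero on arguments of the wrong sizes.

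*Step 2: choose a coordinate.* Let $a_i$ and $b_i$ be the fractions of $S$ and of $T$ whose labels have $i$th bit $1$. These fractions depend only on the profile.

An element of $S$ is determined by its label and its position among the rows with that label. A bit with mean $a$ has entropy at most $\ln2-2(a-\frac12)^2$. Applying subadditivity of entropy to a uniformly random element of $S$ gives
$$\ln p\le\ln\mu+s'\ln2-2\sum_i(a_i-\tfrac12)^2 .$$
The same holds for $T$. Since $p>k/\lambda$,
$$\sum_i\left((a_i-\tfrac12)^2+(b_i-\tfrac12)^2\right)\le\ln(L/p)=O(\eta).$$
There are $s'=\Omega(\lambda)$ coordinates. Hence we can choose $i$ with
$$|a_i-\tfrac12|,\ |b_i-\tfrac12|\ \le\ \delta:=c\sqrt{\eta/\lambda}\ \le\ \tfrac14,$$
where $c\ge1$ is a fixed constant.

*Step 3: split.* Move the rows and columns with $i$th bit $0$ to the front, keeping the order otherwise. By (S), this multiplies all terms with our profile by one known sign. By monotonicity, the matrix now has the form
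$$A=\begin{pmatrix}A_0&B\\0&A_1\end{pmatrix}.$$
Split $S=S^0\cup S^1$ and $T=T^0\cup T^1$ accordingly. The profile determines
$$p_0=|T^0|,\qquad p_1=|S^1|,\qquad \alpha=|S^0|-|T^0|=(b_i-a_i)p.$$
By Step 2, $p_0,p_1\le3p/4$ and $\alpha\le2\delta p$.

If $\alpha<0$, every minor with this profile vanishes, because the columns $T^0$ are supported on fewer than $|T^0|$ rows. So assume $\alpha\ge0$.

For disjoint index sets $Y,Y'$, let $\varepsilon(Y,Y')$ be $-1$ raised to the number of pairs $(y,y')\in Y\times Y'$ with $y>y'$. Apply Laplace expansion along the columns $T^0$, and then along the set $P$ of rows left over from $S^0$. This gives
$$\det A[S,T]=\sum_{\substack{P\subseteq S^0,\ Q\subseteq T^1\\|P|=|Q|=\alpha}}
\varepsilon(S^0\setminus P,P)\,\varepsilon(Q,T^1\setminus Q)\,
\det A_0[S^0\setminus P,T^0]\,\det B[P,Q]\,\det A_1[S^1,T^1\setminus Q].$$

For fixed $P$ and $Q$, both signs factor over the labels. For example, $\varepsilon(Y,P)=\prod_x\varepsilon(Y_x,P)$. Define
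$$f^P_x(Y,Y')=\varepsilon(Y,P)\,f_x(Y\cup P_x,\,Y')\qquad\text{for }x_i=0,$$
$$f^Q_x(Y,Y')=\varepsilon(Q,Y')\,f_x(Y,\,Y'\cup Q_x)\qquad\text{for }x_i=1.$$
The first value is taken to be zero if $Y$ meets $P$, and the second if $Y'$ meets $Q$.

Exchanging the order of summation, the contribution of the profile is, up to the known sign,
$$\sum_{|P|=|Q|=\alpha}\det B[P,Q]\;\Phi(A_0,f^P,p_0)\;\Phi(A_1,f^Q,p_1).$$
Here $P$ ranges over row sets of $B$ and $Q$ over its column sets. Both $A_0$ and $A_1$ are monotone in the remaining coordinates, so we recurse on them.

*Resources.* By (B), a call with parameter $p$ makes at most $2^{O(\sqrt k\,\lambda+\delta p\eta)}$ recursive calls. At depth $d$ we have $p=O((3/4)^dk)$. The total number of calls is therefore
$$2^{O(\sqrt k\,\lambda\eta+\delta k\eta)}=2^{O(\tau)}.$$
We run the recursion depth first. The modified functions are never tabulated: each value is obtained from the data on the stack and one evaluation of an original $f_x$. All intermediate integers have $k^{O(1)}$ bits, so the space is polynomial. ∎

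## 4. Binomial moments

A **system** has a near-linear number of variables $\xi_i$. Each ranges over a set of bit strings of small length. We use three kinds of condition.

- A **test** is a predicate of one variable.
- A **pattern** is a conjunction of at most four tests.
- A **tally** is an equation $\sum_i c_i(\xi_i)=t$, where the $c_i$ take nonnegative integer values of small bit length.

Domain membership, tests and the functions $c_i$ must be computable in polynomial time. For a list $\mathcal P$ of patterns, let $\mathcal P(\xi)$ be the number of its entries that are true under the assignment $\xi$.

**Proposition 3.** *Suppose we are given a system, $O(1)$ tallies, $d=O(1)$ lists $\mathcal P_1,\dots,\mathcal P_d$ of near-linear length, and nonnegative integers $j_1,\dots,j_d=O(k)$. Then*
$$\sum_{\xi\text{ satisfying the tallies}}\ \prod_{a=1}^d\binom{\mathcal P_a(\xi)}{j_a}$$
*can be computed fast.*

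**Proof.** The sum counts pairs $(\xi,J)$ in which $J$ selects $j_a$ entries from each $\mathcal P_a$ and every selected pattern is true under $\xi$. We reduce this count to Lemma 2.

Let $s=\lfloor(\log_2k)/6\rfloor$ and $R=2^s$. Call the points of $\{0,1\}^s$ *nodes*. Let $m\ge k$ be a near-linear upper bound on the total number of variables, patterns and occurrences of tests. Note that $R^6\le m$.

*Placing variables.* The load of a variable is one plus the number of occurrences of tests on it. At most $R$ variables have load above $m/R$. Loop over their $2^{R\lambda^{O(1)}}$ joint values. For each choice, delete the patterns containing a test that has become false, delete the tests that have become true, and adjust the tallies.

Place the other variables one at a time, each on a node of least current load. Every node ends with total load at most $2m/R$.

*Placing patterns.* The type of a pattern is the sequence of nodes holding the variables of its tests. There are at most $2R^4$ types. Distribute the patterns of each type as evenly as possible among the nodes. Every node receives at most $m/R+2R^4=O(m/R)$ patterns.

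*Wires.* Each occurrence of a test is a *wire* from the node of its pattern to the node of its variable. By the even distribution, the number of wires from $x$ to $y$ is at most
$$2m/R^2+8R^4\le w:=\lceil10m/R^2\rceil .$$
Let $\Omega$ be the set of triples $(x,g,i)$ with $x,g\in\{0,1\}^s$ and $1\le i\le w$. Label $(x,g,i)$ by $x$, and order $\Omega$ by label. Then $|\Omega|=O(m)$, and all labels occur equally often.

The $i$th wire from $x$ to $y$ has *start* $(x,x\oplus y,i)$ and *end* $(y,x\oplus y,i)$. Thus the permutation
$$\pi(x,g,i)=(x\oplus g,g,i)$$
of $\Omega$ maps the start of each wire to its end.

*Local counts.* Loop over all ways to split each tally target and each $j_a$ into nonnegative shares, one for each node. There are $2^{R\lambda^{O(1)}}$ ways. For fixed shares, define:

- $\varphi_x(S_x)$ is the number of selections of patterns at $x$ that meet the shares of $x$ and whose wires have exactly the starts $S_x$.
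- $\psi_x(T_x)$ is the number of assignments to the variables at $x$ that meet the shares of $x$ and pass the test of every wire whose end is in $T_x$.

Exhaustive search evaluates either function with $2^{(m/R)\lambda^{O(1)}}=2^{k^{5/6}\lambda^{O(1)}}$ trials, which is fast. The count we need is
$$\sum_{S\subseteq\Omega}\ \prod_x\varphi_x(S_x)\,\psi_x\bigl((\pi S)_x\bigr).\tag{1}$$
Nonzero terms have $|S|\le4\sum_aj_a=O(k)$. We treat each value $p=|S|$ separately.

*Factoring the permutation.* Put
$$E=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad E'=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad\text{so that}\quad EE'E=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
Define an $\Omega\times\Omega$ matrix $U$ with one block for each pair $(g,i)$ and zeros elsewhere. The block is indexed by $x\in\{0,1\}^s$. It is the tensor product with factor $E$ in the coordinates where $g$ is $1$, and the $2\times2$ identity in the others. Define $V$ in the same way from $E'$.

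Then $U$ and $V^{\mathsf T}$ are monotone and have entries in $\{0,\pm1\}$. Moreover, $UVU$ is a signed permutation matrix of $\pi$. So, for $|S|=|T|=p$, the square of $\det (UVU)[S,T]$ is $1$ if $T=\pi S$ and $0$ otherwise. By Cauchy–Binet, this square equals
$$\sum_{H,K,H',K'}\det U[S,H]\,\det V^{\mathsf T}[K,H]\,\det U[K,T]\cdot\det U[S,H']\,\det V^{\mathsf T}[K',H']\,\det U[K',T],\tag{2}$$
where the sum is over $p$-element subsets of $\Omega$.

Let $A=\operatorname{diag}(U,V^{\mathsf T},U,U,V^{\mathsf T},U)$, with the inherited labels. It is monotone. The summand in (2) is the minor of $A$ whose rows and columns in the six blocks are
$$(S,K,K,S,K',K')\qquad\text{and}\qquad(H,H,T,H',H',T).$$
Conversely, a minor of order $6p$ of this shape vanishes unless all six blocks are square, and then all six sets have size $p$.

Having this shape can be checked separately at each label. Let $f_x$ equal $\varphi_x(S_x)\psi_x(T_x)$ if the parts with label $x$ have this shape, and $0$ otherwise. The part of (1) with $|S|=p$ is then exactly $\Phi(A,f,6p)$.

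It remains to make equal labels consecutive. Loop over the numbers of chosen rows and chosen columns of each label in each of the six blocks. There are $2^{O(R\lambda)}$ choices, and each can be enforced by the functions $f_x$. For a fixed choice, sorting by label changes the sum by a known sign, by (S). Lemma 2 now applies. ∎

## 5. Forbidden patterns

Suppose now that each value of $\xi_i$ has a **key** in a set $\mathcal K_i$ of bit strings of small length. Keys and membership in $\mathcal K_i$ must be computable in polynomial time. Assume that
$$\prod_i|\mathcal K_i|\le2^{O(k)}.$$
Let $\mathcal B$ be a near-linear list of *forbidden* patterns. Each has at most three tests, and these tests depend only on keys. Call $\xi$ **valid** if $\mathcal B(\xi)=0$.

**Proposition 4.** *Suppose we are also given $O(1)$ tallies, a near-linear list $\mathcal C$ of patterns, and nonnegative integers $j,b=O(k)$. Then*
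$$\sum_{\xi\text{ valid and satisfying the tallies}}\binom{\mathcal C(\xi)}{j}$$
*can be computed modulo $2^b$ fast.*

**Proof.** Put $t=2\lceil k/\lambda\rceil$ and
$$\rho(\xi)=\sum_{i=0}^t(-1)^i\binom{\mathcal B(\xi)}{i}.$$
If $\xi$ is valid, then $\rho(\xi)=1$. Otherwise $\rho(\xi)=\binom{\mathcal B(\xi)-1}{t}$, because $t$ is even. In particular,
$$0\le\rho(\xi)\le(|\mathcal B|+1)^t=2^{O(k)},$$
and $\rho(\xi)=0$ whenever $1\le\mathcal B(\xi)\le t$.

A *check* is a set of at most $h=\lceil|\mathcal B|/t\rceil$ entries of $\mathcal B$. Note that $h$ is small. An assignment *passes* a check if an even number of these entries are true. Given checks $Q_1,\dots,Q_q$, let $\chi(\xi)$ be $1$ if $\xi$ passes all of them, and $0$ otherwise.

*Step 1: evaluation.* We claim that, for any $q=O(k)$ checks, we can compute
$$\sum_{\xi\text{ satisfying the tallies}}\rho(\xi)\chi(\xi)\binom{\mathcal C(\xi)}{j}\tag{3}$$
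modulo $2^b$ fast.

Add Boolean variables $z_1,\dots,z_q$. Let $\mathcal D$ be the near-linear list of patterns $\beta\wedge(z_i=1)$, for $i\le q$ and $\beta\in Q_i$. Since $-1=1-2$, the binomial theorem gives
$$2^q\chi(\xi)=\sum_z(-1)^{\mathcal D(\xi,z)}\equiv\sum_z\ \sum_{a<q+b}(-2)^a\binom{\mathcal D(\xi,z)}{a}\pmod{2^{q+b}}.$$
Substitute this and the definition of $\rho$ into (3). Modulo $2^{q+b}$, the product of $2^q$ and (3) becomes an integer combination of $O(k^2)$ sums covered by Proposition 3. Dividing its residue by $2^q$ proves the claim.

*Step 2: choosing the checks.* It remains to find $O(k)$ checks for which $\rho\chi$ is exactly the indicator of validity. Both $\rho$ and $\chi$ depend only on the vector $\kappa$ of keys. For a list of checks, put
$$N=\sum_{\kappa\in\prod_i\mathcal K_i}\rho(\kappa)\chi(\kappa).$$
We have $0\le N\le2^{O(k)}$. Hence Step 1 computes $N$ exactly: take the keys as variables, no tallies, $j=0$, and a large enough $b=O(k)$.

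Write $N=N_{\rm valid}+N_{\rm bad}$, separating valid and invalid key vectors. The first term does not depend on the checks. The second is a sum of nonnegative integers, and only vectors with $\mathcal B(\kappa)>t$ contribute to it.

Consider a random check obtained as follows. Draw $h$ entries of $\mathcal B$ independently and uniformly, keep each draw with probability $1/2$, and cancel repeated entries in pairs. If $\mathcal B(\kappa)>t$, some draw is true with probability at least $1-1/e$. Given this, $\kappa$ fails the check with probability $1/2$. Thus $\kappa$ fails with probability more than $1/4$, and so some check multiplies $N_{\rm bad}$ by at most $3/4$.

Start with no checks, and repeatedly add a check that minimizes $N$. Each round tries at most $(|\mathcal B|+1)^h=2^{\lambda^{O(1)}}$ candidates, so it is fast. After a predetermined number $q=O(k)$ of rounds, $N_{\rm bad}<1$, and hence $N_{\rm bad}=0$. For these checks, (3) is the required sum. ∎

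## 6. Preparing the graph

For $X\subseteq V(G)$, let $\operatorname{cost}(X)=|X|-\nu(G[X])$, where $\nu$ is the maximum size of a matching.

**Lemma 5.** *The function $\operatorname{cost}$ is monotone under inclusion, and $\operatorname{cost}(X)\ge|X|/2$. The graph $G$ has an edge dominating set of size at most $k$ if and only if it has a vertex cover of cost at most $k$. Such a cover yields such a set in polynomial time.*

**Proof.** Deleting a vertex of $X$ lowers $\nu(G[X])$ by at most one, and $\nu(G[X])\le|X|/2$. This proves the first sentence.

Let $D$ be an edge dominating set, let $X=V(D)$, and let $M$ be a maximal matching within $D$. Every edge of $D\setminus M$ meets $V(M)$, so $|X|\le|D|+|M|$. Hence $\operatorname{cost}(X)\le|D|$.

Conversely, let $X$ be a vertex cover. Take a maximum matching of $G[X]$, and add one edge of $G$ at each unmatched vertex of $X$ that is not isolated in $G$. This is an edge dominating set of size at most $\operatorname{cost}(X)$. ∎

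Compute a maximal matching of $G$, and let $Z_0$ be its vertex set. If it has more than $2k$ edges, there is no vertex cover of size at most $2k$, and we reject. So assume $|Z_0|\le4k$.

**Lemma 6.** *We can enumerate, fast, sets $C\subseteq V(G)$ such that $|C|\le2k$ and $G-C$ has maximum degree at most $\lambda$. Every vertex cover of size at most $2k$ contains one of these sets.*

**Proof.** Start with $C=\varnothing$. While $G-C$ has a vertex $v$ of degree above $\lambda$, branch by adding to $C$ either $v$ or all its neighbors in $G-C$. Abandon a branch once $|C|>2k$. A vertex cover containing $C$ contains one of the two extensions.

A root-to-leaf path has at most $2k+1$ steps, of which at most $2k/\lambda+1$ are of the second kind. By (B), the tree has size $2^{O(k\eta/\lambda)}$. We traverse it depth first. ∎

For such a set $C$, define
$$Z=Z_0\cup C,\qquad O=N(Z\setminus C)\setminus Z,\qquad W=Z\cup O.$$
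Then $|Z|\le6k$, $|O|\le4k\lambda$ and $|W|\le10k\lambda$. For an independent set $I\subseteq Z\setminus C$, put
$$X_I=(Z\setminus I)\cup N(I)\subseteq W.$$
Since $Z$ is a vertex cover, so is $X_I$.

If $X\supseteq C$ is a vertex cover, then $I=Z\setminus X$ is independent and $X_I\subseteq X$. Lemmas 5 and 6 therefore give:

> **(R)** The answer is yes if and only if $\operatorname{cost}(X_I)\le k$ for some enumerated $C$ and some independent $I\subseteq Z\setminus C$.

The graph $G[W]$ may still be dense, because of the edges at $C$. The next lemma restricts the edges that a matching needs.

**Lemma 7.** *Let $\Delta=(14\lambda^2)^2$. We can enumerate, fast, spanning subgraphs $F$ of $G[W]$ of maximum degree at most $\Delta$, such that every $X\subseteq W$ satisfies $\nu(F[X])=\nu(G[X])$ for at least one of them.*

**Proof.** Give the edges of $G[W]$ distinct powers of two as weights. Call a matching *canonical* if it is the unique lightest matching with its vertex set. A subset of a canonical matching is canonical, since a lighter replacement for the subset would give a lighter replacement for the whole.

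The canonical matching on a given vertex set, if one exists, can be computed in polynomial time by a weighted matching algorithm. Put $r=\lceil k/\lambda\rceil$. By looping over vertex sets and using (B), we can enumerate the canonical matchings with at most $r$ edges fast.

For an edge set $K$, let $n(K)$ be the number of canonical $r$-edge matchings containing $K$. We recompute this number by enumeration whenever it is needed. We have
$$n(\varnothing)\le\binom{|W|}{2r}\le\left(\frac{e|W|}{2r}\right)^{2r}\le\Delta^r.$$

For every canonical $K$ with $|K|<r$, output the graph with edge set
$$F_K=\begin{cases}\{e:\ n(K\cup\{e\})\ge n(K)/\Delta\}&\text{if }n(K)>0,\\ K&\text{if }n(K)=0.\end{cases}$$
In both cases $K\subseteq F_K$. A matching has at most one edge at a vertex $v$, so $\sum_{e\ni v}n(K\cup\{e\})\le n(K)$. Hence $F_K$ has maximum degree at most $\Delta$.

Every $G[X]$ has a canonical maximum matching. It therefore suffices to show that each canonical matching $M$ lies in some $F_K$. If $|M|<r$, take $K=M$.

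Otherwise, suppose that no $F_K$ contains $M$. Start with $K_0=\varnothing$, and obtain $K_{i+1}$ from $K_i$ by adding an edge of $M\setminus F_{K_i}$. Each $K_i$ with $i\le r$ extends to an $r$-edge subset of $M$, so $n(K_i)\ge1$. But $n(K_{i+1})<n(K_i)/\Delta$ for all $i<r$, which gives $n(K_r)<1$. This is a contradiction. ∎

Proposition 4 counts only modulo $2^{O(k)}$, whereas $F$ may have many more than $2^{O(k)}$ matchings on a given vertex set. Edge weights remove this difficulty.

**Lemma 8.** *For each such $F$ we can compute, fast, nonnegative integer edge weights $\omega$ with $O(\lambda^2)$ bits and the following property. For any disjoint $A,B\subseteq W$ with $|A|=|B|\le k$, the bipartite subgraph of $F$ between $A$ and $B$ has at most $2^{4k}$ perfect matchings of minimum weight.*

**Proof.** Let the edges of $F$ be $e_1,\dots,e_m$. There are $2^{O(\lambda^2)}$ even cycles of length at most $4\lambda$. Along each, the alternating sum of the numbers $2^i$, for its edges $e_i$, is a nonzero integer of absolute value below $2^{m+1}$. This integer has at most $m+1$ prime divisors.

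Hence some prime $p\le2^{O(\lambda^2)}$ divides none of these sums. Find it by exhaustive search, and set $\omega(e_i)=2^i\bmod p$. Every even cycle of length at most $4\lambda$ now has nonzero alternating weight.

Suppose a perfect matching between $A$ and $B$ exists, and let $H$ be the union of all those of minimum weight. By linear programming duality for bipartite matching, there are numbers $y_v$ with $\omega(ab)=y_a+y_b$ on every edge of $H$. So every cycle of $H$ has alternating weight zero, and $H$ has girth above $4\lambda$.

A graph with this girth and minimum degree at least three has at least $2^{2\lambda-1}>2k$ vertices. Thus every nonempty subgraph of $H$ has a vertex of degree at most two. It follows that $H$ has at most $4k$ edges, and so at most $2^{4k}$ matchings. ∎

## 7. Proof of Theorem 1

Loop over the sets $C$ of Lemma 6 and the graphs $F$ of Lemma 7, and compute $\omega$ by Lemma 8.

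An arbitrary subset of $O$ of size $2k$ may take $\Theta(k\eta)$ bits to describe, which is too many for the keys. We will identify $X_I\cap O$ by hash values instead.

### Intervals and hashing

Fix an order on $O$. Loop over its partitions into at most $6k/\lambda+1$ intervals $O_1,\dots,O_g$, each of length at most $\lambda^2$. This loop is fast by (B).

For every $X$ with $|X|\le2k$, one of these partitions has $|X\cap O_i|\le\lambda$ for all $i$. To obtain it, cut after every $\lambda^2$th vertex of $O$ and after every $\lambda$th vertex of $X\cap O$.

We use the perfect hash families of Naor, Schulman and Srinivasan [10]. For $a\le n$, they construct a family of $e^aa^{O(\log a)}\log n$ maps $[n]\to[a]$ such that every set of at most $a$ elements is mapped injectively by some member. The construction is deterministic and takes time $2^{O(a)}n^{O(1)}$.

Take $n=\lambda^2$ and $a=\lambda$. This gives a family $\mathcal H$ of size $2^{O(\lambda)}$ in polynomial time. We apply its members to each interval through the positions in that interval.

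### The system

There is one variable for each vertex of $Z$ and one for each interval. For each of its vertices $v$, a variable records:

- whether $v$ belongs to a set $X$, where membership is compulsory for $v\in C$;
- if $v\in X$, a role: *left*, *right* or *single*;
- if $v$ is left or right, a *mate*, which is a neighbor of $v$ in $F$;
- if $v\in X\cap O$, a *witness*, which is a neighbor of $v$ in $G$ that lies in $Z\setminus C$.

The variable of $O_i$ also records a function $h_i\in\mathcal H$. Each value is encoded by a unique string of small length. Write $I=Z\setminus X$.

**Keys.** The key of a vertex $u\in Z$ says whether $u\in X$. The key of $O_i$ is the pair $(h_i,\ h_i(X\cap O_i))$. The number of key vectors is at most
$$2^{6k}(|\mathcal H|2^\lambda)^g=2^{O(k)}.$$

**Forbidden patterns.** Below, $u$ and $u'$ range over $Z\setminus C$. The list $\mathcal B$ contains:

- **(F1)** for each edge $uu'$: "$u\in I$ and $u'\in I$";
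- **(F2)** for each edge $uw$ with $w\in O_i$: "$u\in I$ and $h_i(w)\notin h_i(X\cap O_i)$";
- **(F3)** for each pair of edges $uw,u'w'$ with distinct $w,w'\in O_i$, allowing $u=u'$: "$u\in I$, $u'\in I$ and $h_i(w)=h_i(w')$".

Each pattern has at most three tests and depends only on keys. The list is near-linear, because $G-C$ has maximum degree at most $\lambda$ and the intervals have length at most $\lambda^2$.

**Confirmations.** The near-linear list $\mathcal C$ contains:

- for each ordered pair $(a,a')$ adjacent in $F$: "$a$ is left with mate $a'$, and $a'$ is right with mate $a$";
- for each edge $wu$ with $w\in O$ and $u\in Z\setminus C$: "$w\in X$ has witness $u$, and $u\in I$".

At most one entry is true for each left vertex, and at most one further entry for each vertex of $X\cap O$.

Call a valid assignment a **certificate** if, for some $\ell$, it has $\ell$ left vertices and $\ell$ right vertices, and
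$$\mathcal C(\xi)=\ell+|X\cap O|,\qquad |X|-\ell\le k.$$
In a certificate, every witness lies in $I$, and the mates form a perfect matching in $F$ between the left and right vertices. Since $2\ell\le|X|$, we also have $\ell\le k$ and $|X|\le2k$.

### Certificates are correct

**Claim 9.** *In every certificate, $I$ is independent, $X=X_I$, and $\operatorname{cost}(X)\le k$. If the answer is yes, some iteration of the loops has a certificate.*

*Proof.* By (F1), $I$ is independent. The witnesses show that $X\cap O\subseteq N(I)$.

Now let $w\in N(I)\cap O_i$. By (F2), some $w'\in X\cap O_i$ has $h_i(w')=h_i(w)$. Since $w'\in N(I)$, (F3) forces $w'=w$. Hence $X\cap O=N(I)\cap O$, so $X=X_I$. The mates give $\operatorname{cost}(X)\le|X|-\ell\le k$.

Conversely, take $C$ and $I$ from (R), and let $X=X_I$. Then $|X|\le2k$. Choose $F$ with $\nu(F[X])=\nu(G[X])$, and a partition with $|X\cap O_i|\le\lambda$ for all $i$. Choose each $h_i$ injective on $X\cap O_i$. Give each vertex of $X\cap O$ a witness in $I$, and take the roles and mates from a maximum matching of $F[X]$. The result is a certificate. ∎

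### Certificates can be detected

Number the vertices of $Z$. The *weight* of an assignment is the sum of two terms:

- the sum of $\omega(aa')$ over all left vertices $a$, where $a'$ is the mate of $a$;
- the sum, over all $w\in X\cap O$, of the number of the witness of $w$.

Weights are nonnegative integers bounded by $2^{O(\lambda^2)}$.

Loop over all weights $y$ in this range and all nonnegative integers $x_Z,x_O,\ell$ with $2\ell\le x_Z+x_O\le k+\ell$. Impose the five tallies
$$|X\cap Z|=x_Z,\quad |X\cap O|=x_O,\quad \#\text{left}=\ell,\quad \#\text{right}=\ell,\quad \text{weight}=y.$$
Under these tallies $\mathcal C(\xi)\le\ell+x_O$. Thus $\binom{\mathcal C(\xi)}{\ell+x_O}$ is $1$ if equality holds and $0$ otherwise.

Proposition 4 therefore computes the number of certificates with these tallies modulo $2^b$, for any chosen $b=O(k)$. A nonzero residue proves that a certificate exists.

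Conversely, suppose that certificates exist for some $(x_Z,x_O,\ell)$, and let $y$ be their least weight. We bound the number of those with weight $y$.

Fix $I$, the hash functions and the roles. By Claim 9, this also fixes $X$. We may replace any witness by another neighbor in $I$, or replace the mates by any perfect matching in $F$ between the left and right vertices. The result is still a certificate with the same $(x_Z,x_O,\ell)$.

So, in a certificate of weight $y$, each witness is the lowest-numbered neighbor in $I$, and the mates form a perfect matching of minimum weight. By Lemma 8, the number of certificates of weight $y$ lies between $1$ and
$$2^{6k}\cdot|\mathcal H|^g\cdot3^{2k}\cdot2^{4k}=2^{O(k)}.$$
Choose $b=O(k)$ so that $2^b$ exceeds this bound. The residue for weight $y$ is then nonzero. Hence we can decide, fast, whether a certificate exists. By Claim 9 and (R), this decides the instance.

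### Finding a solution

Fix an iteration that has a certificate. The detection argument still works if the domains of some vertices of $Z$ are restricted to "in $X$" or to "not in $X$". We can therefore fix these choices one vertex at a time while keeping a certificate.

After at most $6k$ further tests we know $I$. Lemma 5 turns $X_I$ into an edge dominating set of size at most $k$.

The whole algorithm consists of a constant number of nested fast loops around fast computations. It runs in time $2^{O(\tau)}|G|^{O(1)}$ and polynomial space. This proves Theorem 1. ∎

## 8. Concluding remarks

The improvement is asymptotic, and the algorithm is not meant to compete with [3] for practical values of $k$.

Further progress is tied to SAT. Given a Vertex Cover instance $(G,k)$, add $k$ pairwise nonadjacent vertices, each joined to all old vertices and to its own new leaf. An edge dominating set must touch each of these $k$ vertices. So the new graph has an edge dominating set of size at most $k$ exactly when $G$ has a vertex cover of size at most $k$.

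The standard reduction from 3-SAT with $M$ clauses to Vertex Cover has $k=O(M)$. An exponent $o(k/\sqrt{\log k})$ for Edge Dominating Set would therefore improve the $2^{O(M/\sqrt{\log M})}$ bound for 3-SAT quoted in [4]. Whether the remaining factor $(\log\log k)^{3/2}$ can be removed is left open.
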